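\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\numero}[1]{\refstepcounter{section}
\begin{center}{\bf \thesection .\ #1}\end{center}\nopagebreak}
\newcommand{\subnumero}[1]{\begin{center}{\em #1}\end{center}\nopagebreak}
\newcommand{\eop}{\hfill $\Box$\vspace{.1in}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\cc}{{\bf C}}
\newcommand{\zz}{{\bf Z}}
\newcommand{\pp}{{\bf P}}
\newcommand{\Oo}{{\cal O}}
\newcommand{\Aa}{{\cal A}}
\newcommand{\Ee}{{\cal E}}
\newcommand{\Hh}{{\cal H}}
\newcommand{\Pp}{{\cal P}}
\newcommand{\Ss}{{\cal S}}
\newcommand{\Tt}{{\cal T}}
\newcommand{\Bun}{{\rm Bun}}
\newcommand{\Map}{{\rm Map}}
\newcommand{\tp}{^{\rm top}}
\newcommand{\Kst}{\widetilde{K}^{\rm sst}}

\begin{document}

\begin{center}
{\bf \Large The topological realization of the stack\\[4pt] of vector bundles}
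\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\bf Introduction}
\end{center}

In \cite{Simpson} Simpson attaches a homotopy type to every stack over $\cc$. After computing several examples he asks for a description of this homotopy type for moduli stacks of vector bundles, other than the one given by their presentation as quotients. Let $X$ be a smooth projective variety of dimension $n$, and let $\Bun_r$ be the stack of all vector bundles of rank $r$ on $X$. Since this is the stack of maps from $X$ to $BGL_r$, there is a natural candidate for the answer, and a map
$$
\Bun_r\tp \rightarrow \Map(X,BU(r)).
$$
The homotopy fiber $\Phi(E)$ of this map over a topological bundle $E$ is the space of holomorphic structures on $E$.

On a curve every $\bar\partial$-operator is integrable, so $\Phi(E)$ is an affine space and the map is an equivalence. This is the starting point of Atiyah and Bott \cite{AB}; see Teleman \cite{Teleman} for the statement in terms of stacks. In higher dimension $\Phi(E)$ is cut out by the quadratic equation $\bar\partial^2=0$. Already on $\pp^2$ the stack of bundles with fixed Chern classes has infinitely many irreducible components.

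We prove that the theorem of Atiyah and Bott nevertheless holds in dimension two: {\em on a smooth projective surface, the space of holomorphic structures on any topological vector bundle is empty or contractible} (Theorem \ref{surfaces}). There is no condition on the surface, the rank or the Chern classes. In particular, topologically isomorphic bundles are deformation equivalent. The stack of bundles of a given topological type has the homotopy type of the classifying space of the gauge group, and its rational cohomology is free on the Atiyah--Bott classes.

In dimension three and higher, Griffiths groups rule out such a statement. We prove that for $r>n$ the whole discrepancy is one of $K$-theory: {\em $\Phi(E)$ is the homotopy fiber of the map from the semi-topological $K$-theory of $X$ to its topological $K$-theory} (Theorem \ref{main}). This determines the entire homotopy type of $\Bun_r\tp$, not only a range of its homotopy groups. For example $\Phi(E)$ is contractible for every bundle of rank $>n$ on $\pp^n$. The bound is the one in Bass's cancellation theorem for affine varieties, and the statement is false in general for $r\leq n-2$.

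Here is the closest earlier work that I know. On a Stein manifold the comparison with topology is Grauert's Oka principle. For projective $X$ it has been studied after group completion, which in effect makes the rank infinite. This is the semi-topological $K$-theory of Friedlander and Walker \cite{FW}. It was computed for surfaces and some other varieties by Friedlander, Haesemeyer and Walker \cite{FHW}, whose result we use. Blanc \cite{Blanc} identified it with the realization of the stack of perfect complexes, and Gross \cite{Gross} deduced the homology of that stack in the cases covered by \cite{FHW}. In fixed rank, Str\o mme \cite{Stromme} proved connectedness for rank two bundles with fixed Chern classes on $\pp^2$; see also \cite{AKW}.

The Atiyah--Jones problem \cite{AJ,Taubes,BHMM} is a different comparison. It concerns stable bundles, in a range of degrees which grows with $c_2$. Our theorems hold in all degrees and for all $c_2$, including values for which there are no stable bundles.

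{\em Caution:} The unstable bundles are essential here. Moduli spaces of stable bundles on surfaces can have arbitrarily many connected components \cite{CHK}, and all our homotopies pass through very unstable bundles.

The idea of the proof is as follows. Suppose $W$ is a bundle with a nilpotent endomorphism $\beta$ killing a nowhere zero section $f$, and suppose $(\alpha,\beta):V\oplus W\rightarrow W$ is surjective. The kernel of $(\alpha,\beta+t)$ is isomorphic to $V$ for $t\neq 0$, while for $t=0$ it has the nowhere zero section $(0,f)$. So after a deformation we can split off a trivial line bundle from $V$. We construct $(\alpha,\beta)$ one row at a time, in families and relative to a boundary. This requires a theorem of Segal's type \cite{Segal} on sections without zeros, which we deduce from its homological version, due to Aumonier \cite{Aumonier}. Rank two on a surface is outside the range of this argument and is treated using two explicit monads.

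Throughout, $X$ is a smooth connected complex projective variety of dimension $n\geq 1$, and $\Oo(1)$ is very ample. ``Equivalence'' and ``contractible'' are meant in the weak sense. A map is $q$-connected if its homotopy fibers are $(q-1)$-connected.

\numero{The space of holomorphic structures}

Let $B$ be a finite CW complex and $Y$ a projective variety. A {\em family} of bundles on $Y$ over $B$ is a complex vector bundle $V$ on $B\times Y$ with a holomorphic structure on each slice $V_b$. We require that locally on $B$ it is pulled back from an algebraic bundle on $S\times Y$, with $S$ of finite type, by a continuous map to $S\tp$. A section or homomorphism of families is {\em holomorphic} if it is continuous, and holomorphic on each slice. A {\em concordance} is a family over $B\times[0,1]$.

We use two standard facts without further comment. First, homomorphisms between algebraic families are parametrized by a scheme over the base, so kernels of holomorphic surjections and quotients by holomorphic subbundles are again families. Second, Serre's theorems hold uniformly over $B$: for large $c$ the $V_b(c)$ are generated by global sections and have no higher cohomology, and the $H^0(V_b(c))$ form a vector bundle over $B$. Thus, after a large twist, holomorphic sections can be lifted along a given surjection or extended from a given subvariety. The set of choices is convex, so a choice made over a subcomplex extends over $B$.

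Let $\Pp_r$ be the stack of pairs consisting of a bundle of rank $r+1$ on $X$ and a nowhere zero section.

\begin{lemma}
\label{classify}
The space $\Bun_r\tp$ classifies families of rank $r$. That is, a map $B\rightarrow\Bun_r\tp$ determines a family, and a family over $B$ which is given by such a map over a subcomplex is given by an extension of that map. In the same way $\Pp_r\tp$ classifies families with a nowhere zero holomorphic section.
\end{lemma}
{\em Proof:}
The $m$-regular bundles with a given Hilbert polynomial form an open substack $[Q/GL_N]$, with $Q$ quasiprojective. Its realization is the Borel construction of $Q\tp$ \cite[\S 8]{Simpson}. A family of such bundles is the same as a principal $GL_N(\cc)$-bundle on $B$, that of bases of $H^0(V_b(m))$, with an equivariant map to $Q\tp$. Its classifying maps are the sections of the associated bundle with contractible fiber $EGL_N(\cc)$. Now pass to the union over $m$, with which realization commutes. The proof for $\Pp_r$ is the same.
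\eop

Forgetting the holomorphic structure gives $\Bun_r\tp\rightarrow\Map(X,BU(r))$. We define $\Phi(E)$ to be its homotopy fiber over the topological bundle $E$. By the lemma, $\Phi(E)$ classifies {\em marked families}, meaning families $V$ with a topological isomorphism $V\cong B\times E$.

{\em Remark:} This agrees with the description by integrable $\bar\partial$-operators, which we shall not use. For a compact family of such operators and large $c$, elliptic theory makes the spaces $H^0(E_b(c))$ a vector bundle of generating sections. This gives, locally on $B$, a continuous map to the scheme of morphisms from $X$ to a Grassmannian, hence a marked family. Conversely a marking can be approximated by one which is smooth along $X$.

\begin{lemma}
\label{pairs}
The morphism $\Bun_r\rightarrow\Pp_r$ given by $\Ee\mapsto(\Ee\oplus\Oo,(0,1))$ induces an equivalence of realizations.
\end{lemma}
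{\em Proof:}
A left inverse is $(V,\tau)\mapsto V/\Oo\tau$. For $u\in{\bf A}^1$ consider $(V\oplus\Oo)/\Oo(\tau,-u)$ with the section $(0,1)$. This is $(V,\tau)$ for $u=1$, and $(V/\Oo\tau\oplus\Oo,(0,1))$ for $u=0$.
\eop

\subnumero{Infinite rank}

Let $\Kst(X)$ denote the rank zero part of the semi-topological $K$-theory space of $X$. Its $\pi_0$ is the group of rank zero classes in $K_0(X)$ modulo algebraic equivalence, and there is a natural map $\Kst(X)\rightarrow\Map(X,BU)$ \cite{FW}. The following lemma is essentially known; compare \cite[\S 4]{Blanc}.

\begin{lemma}
\label{limit}
The maps $\Ee\mapsto[\Ee]-r[\Oo]$ identify the homotopy colimit of the spaces $\Bun_r\tp$ under $\Ee\mapsto\Ee\oplus\Oo$ with $\Kst(X)$, compatibly with the maps to $\Map(X,BU)$.
\end{lemma}
{\em Proof:}
Semi-topological $K$-theory is the realization of the presheaf of connective spectra $S\mapsto K(X\times S)$ on affine schemes \cite{AH}. This is computed by the $S_{\bullet}$-construction on vector bundles. By the Rees construction, passing from a filtered bundle to its graded pieces is an ${\bf A}^1$-homotopy equivalence of stacks. So the realization is the group completion of the $E_\infty$-space $M=\coprod_r\Bun_r\tp$.

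The cyclic permutation of $\Oo^3$ is connected to the identity in $GL_3(\cc)$. It follows that the telescope of $\oplus\Oo$ on $M$ is the $E_\infty$-space obtained from $M$ by inverting $\Oo$ \cite[Proposition 5.1]{BEHKSY}. Every bundle is a quotient of some $\Oo(-c)^N$, which is a subbundle of a trivial bundle, and extensions deform to direct sums. Therefore inverting $\Oo$ inverts all of $\pi_0(M)$.
\eop

\numero{Sections without zeros}

In this section $Y$ is smooth and projective of pure dimension $m$, with a very ample line bundle $\Hh$ and an effective divisor $D$, possibly empty or nonreduced. Fix a holomorphic section $s_0$ of a bundle or family $F$. We call a section {\em congruent} if it is the sum of $s_0$ and a holomorphic section of $F(-D)$.

\begin{theorem}
\label{sections}
For all $m$ and $q$ there is an integer $k$ with the following property. Let $(B,A)$ be a finite CW pair of dimension $\leq q$, and $F$ a family of rank $>m$ on $Y$ over $B$. Suppose that each $F_b(-D)\otimes\Hh^{-k}$ is generated by global sections and that each $F_b(-D)$ has no higher cohomology. Let $s$ be a continuous nowhere zero section of $F$, equal to $s_0$ at the points of $B\times D$ and congruent over $A$. Then $s$ is homotopic through nowhere zero sections, relative to $(A\times Y)\cup(B\times D)$, to a congruent section.
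\end{theorem}

Usually the following case will be enough.

\begin{corollary}
\label{easy}
Suppose $D$ is smooth or empty, and $F_1$ and $F_2$ are families whose ranks have sum $>m$. If $c_1$ and $c_2$ are large, then any continuous nowhere zero section of $F_1\otimes\Hh^{c_1}\oplus F_2\otimes\Hh^{c_2}$ which is holomorphic on $A\times Y$ and on $B\times D$ is homotopic, through nowhere zero sections and relative to these subspaces, to a holomorphic one.
\end{corollary}
{\em Proof:}
Take for $s_0$ a holomorphic extension of the restriction to $B\times D$.
\eop

We need two lemmas for the proof of the theorem.

\begin{lemma}
\label{dense}
Let $\ell:{\cal B}\rightarrow{\cal B}'$ be a continuous affine map of affine Banach spaces with dense image, and let $\Omega\subset{\cal B}'$ be open. Then $\ell^{-1}(\Omega)\rightarrow\Omega$ is an equivalence.
\end{lemma}
{\em Proof:}
Take a disc in $\Omega$ with a lifting of its boundary. By a partition of unity, the lifting extends to a disc in ${\cal B}$ whose image is uniformly as close as we like to the given disc. The linear homotopy between the two then stays in $\Omega$.
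\eop

Suppose now that $B$ is a point, $Y$ is connected, $m\geq1$, and $s_0$ has no zero on $D$. Let $\Aa$ be the affine space of congruent sections and $U\subset\Aa$ the subset of those without zeros. Let $\Gamma$ be the space of continuous nowhere zero sections equal to $s_0$ at the points of $D$.

\begin{lemma}
\label{pointwise}
If $k$ is large in terms of $m$ and $q$, then under the hypotheses of Theorem \ref{sections} the map $U\rightarrow\Gamma$ is $q$-connected.
\end{lemma}
{\em Proof:}
We use the following case of \cite[Theorem 1.1]{Aumonier}, which extends work of Segal \cite{Segal} and Mostovoy \cite{Mostovoy}. Given a $k$-jet ample bundle on $Y$ and a closed subvariety of codimension $\geq m+1$ in its total space, the inclusion of the holomorphic sections avoiding the subvariety into the continuous ones is an isomorphism on integral homology in degrees $<k$.

The bundle $F(-D)$ is $k$-jet ample, being the tensor product of $\Hh^k$ with a globally generated bundle. The vectors of $F(-D)$ which map to $-s_0$ in $F$ form a closed subvariety, which is a section over $Y-D$ and is empty over $D$. Together with Lemma \ref{dense} this gives
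\begin{equation}
\label{homology}
H_j(U,\zz)\cong H_j(\Gamma,\zz)\qquad (j<k).
\end{equation}
If $F$ has rank $\geq m+2$ then $\Aa-U$ has complex codimension $\geq2$, both spaces are simply connected, and we are done.

Suppose the rank is $m+1$. Then $\Gamma$ is equivalent to a space of relative sections of an oriented $S^{2m+1}$-bundle. It is connected and nilpotent \cite{Moller}, and
$$
\pi_1(\Gamma)=H^{2m}(Y,D;\zz)=\zz .
$$
The integer attached to a loop is the algebraic number of zeros of a disc of sections which it bounds. Following Segal's strategy for rational functions, we show that $U$ is also nilpotent in a range.

{\em Step 1: a projection.}
A general section $v$ of $F(-D)\otimes\Hh^{-k}$ has no zero, so it defines a line subbundle $\Hh^k(D)\subset F$. Since $\dim D<m$, we may assume that this line does not contain $s_0$ at any point of $D$. Let $F'$ be the quotient bundle, of rank $m$. Let $\Aa'$ be the quotient of $\Aa$ by the translations $s\mapsto s+hv$ with $h\in H^0(\Hh^k)$. A point of $\Aa'$ determines a section $\bar s$ of $F'$ without zeros on $D$.

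We claim that outside a closed subvariety of $\Aa'$ of codimension $>q$, the section $\bar s$ has finitely many zeros and at least one of them is simple.

The germs $(\cc^m,0)\rightarrow(\cc^m,0)$ whose zero is nonisolated or of multiplicity $>N$ are defined by an algebraic condition on $N$-jets. These sets of germs decrease with $N$, and every jet is the jet of a germ with an isolated zero. So their codimension tends to infinity (this is Tougeron's argument). Choose $N$ for which it exceeds $m+q$, and take $k\geq 2(q+1)(N+1)$.

Jet ampleness at the points of $Y-D$ now has three consequences. Outside codimension $>q$, all zeros of $\bar s$ are isolated of multiplicity $\leq N$. Outside codimension $>q$, at most $q$ zeros fail to be simple, since a nonsimple zero at a given point imposes $m+1$ conditions. Finally some $\bar s$, and hence every nearby one, has at least $qN+1$ simple zeros, so $c_m(F')>qN$. The multiplicities add up to $c_m(F')$, and the claim follows.

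Let $\Aa^\circ\subset\Aa'$ be the complement of this subvariety and $p:U^\circ\rightarrow\Aa^\circ$ the part of $U$ above it. We may assume $q\geq2$. Then $\Aa^\circ$ is simply connected and $U^\circ\rightarrow U$ is $(2q+1)$-connected.

{\em Step 2: the fibers.}
If $\bar s$ has zeros $y_1,\ldots,y_l$, the fiber of $p$ is the complement in an affine space of the $l$ hyperplanes $s(y_i)=0$. Any $k+1$ or fewer of their linear parts are independent. For $l\leq k+1$ the fiber is therefore equivalent to a torus. For larger $l$, the arrangement cut out on a general $k$-plane is in general position, so its complement is the $k$-skeleton of a torus \cite{Hattori}. The inclusion of this complement in the fiber is $k$-connected \cite{HL}. In both cases the fiber has $\pi_1=\zz^l$ and $\pi_j=0$ for $1<j<k$. A meridian of the hyperplane belonging to a simple zero bounds a disc of sections with exactly one zero, which is transversal. Hence $\zz^l\rightarrow\pi_1(\Gamma)$ is onto.

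The morphism $p$ is smooth and surjective with connected fibers, so by \cite[Lemma 1.5]{Nori} the sequence $\pi_1(\mbox{general fiber})\rightarrow\pi_1(U^\circ)\rightarrow\pi_1(\Aa^\circ)$ is exact. Thus $\pi_1(U)$ is abelian, and by (\ref{homology}) it is isomorphic to $\pi_1(\Gamma)$.

{\em Step 3: the universal covers.}
Let $R=\zz[T,T^{-1}]$ be the local system given by the group ring of $\pi_1(\Gamma)$. For $j<k$ the $j$-th homology of a fiber of $p$ with coefficients in $R$ is $H_j(\zz^l,R)$. Here $T$ acts trivially, because it comes from an element of the abelian group $\zz^l$. Let $d$ and $e$ be the complex dimensions of the base and the fibers. By base change and Poincar\'e duality, $T$ acts trivially on the sheaves ${\bf R}^bp_!R$ for $b>2e-k$. In the spectral sequence
$$
H^a_c(\Aa^\circ,{\bf R}^bp_!R)\ \Rightarrow\ H_c^{a+b}(U^\circ,R)=H_{2d+2e-a-b}(U^\circ,R)
$$
we have $a\leq 2d$, so only these sheaves contribute to homology in degrees $<k$. Therefore $T-1$ is nilpotent on $H_j(U,R)$ for $j\leq q$.

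It is nilpotent on each $H_j(\Gamma,R)$ since $\Gamma$ is a nilpotent space \cite[II.2]{HMR}. So it is nilpotent on $H_j(\Gamma,U;R)$ for $j\leq q$. It is also surjective there, since its cokernel injects into $H_j(\Gamma,U;\zz)=0$. These groups therefore vanish, and the Hurewicz theorem for the universal covers finishes the proof.
\eop

{\em Proof of Theorem \ref{sections}:}
For $m=0$ there is nothing to prove, and we may treat the components of $Y$ separately. For $b\in B$ let $P_b$ be the space of paths in $\Gamma_b$ from $s_b$ to a point of $U_b$. It is $(q-1)$-connected by Lemma \ref{pointwise}. The union of the $P_b$ is open in a bundle of affine Banach spaces over $B$, so the $P_b$ form a lower semicontinuous and equi-locally contractible family. For such a family, with $(q-1)$-connected members over a base of dimension $\leq q$, Michael's selection theorem \cite[Theorem 1.2]{Michael} says that a section over a closed subset extends. Apply this to the constant paths over $A$.
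\eop

\numero{Statement of the main theorems}

\begin{theorem}
\label{main}
Let $X$ be a smooth connected projective variety of dimension $n$, and let $r>n$. Then the square
$$
\begin{array}{ccc}
\Bun_r\tp & \rightarrow & \Map(X,BU(r))\\
\downarrow && \downarrow\\
\Kst(X) & \rightarrow & \Map(X,BU)
\end{array}
$$
is homotopy cartesian.
\end{theorem}

\begin{theorem}
\label{surfaces}
Let $X$ be a smooth connected projective surface and $E$ a topological complex vector bundle on $X$, of any rank $r\geq 1$. If $c_1(E)$ lies in the N\'eron--Severi group then $\Phi(E)$ is contractible, and otherwise it is empty. Equivalently, $\Bun_r\tp\rightarrow\Map(X,BU(r))$ is an equivalence onto the union of the components with algebraic first Chern class.
\end{theorem}

For Theorem \ref{main} we compare rank $r$ with rank $r+1$. The next section constructs the degenerations described in the introduction, and the one after it contains the main lemma. Theorem \ref{surfaces} is proved in \S\ref{ranktwo}.

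\numero{Triangular systems}

In this section and the next we work in the following situation. The base $B$ is a closed disc of any dimension $\geq0$, with boundary $A$. We are given a family $V$ of rank $r+1\geq n+2$ over $B$ and a {\em continuous} nowhere zero section $\tau$. Over $A$ we are given a holomorphic decomposition $V=\Ee\oplus\Oo$ in which $\tau=(0,1)$.

The decomposition extends topologically over $B$, and $B$ is contractible. So we identify $V$, as a topological bundle, with a constant family $E\oplus\cc$, compatibly with $\tau$ and with the decomposition over $A$.

We will choose positive integers $c_0,\ldots,c_n$ and sections $f_i\in H^0(\Oo(c_i))$. Put
$$
W_i=\Oo(c_0)\oplus\cdots\oplus\Oo(c_{i-1}),\qquad f_{<i}=(f_0,\ldots,f_{i-1}),
$$
and let $Z_i$ be the zero scheme of $f_{<i}$. Thus $W_0=0$ and $Z_0=X$. Each $f_{<i}$ will be transversal to the zero section, so $Z_i$ is smooth of codimension $i$ and $Z_{n+1}$ is empty.

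An {\em $i$-system} is a surjection
$$
M=(\alpha,\beta):V\oplus W_i\rightarrow W_i
$$
such that $\beta$ is strictly lower triangular and $\beta f_{<i}=0$. Its $j$-th row, for $0\leq j<i$, is thus a map $(\alpha_j,\beta_j):V\oplus W_j\rightarrow\Oo(c_j)$ with $\beta_jf_{<j}=0$. The system is {\em special} if $\alpha_j(\tau)$ vanishes on $Z_j$ for each $j$.

Let $\Ss_i$ be the space of continuous $i$-systems for the bundle $E\oplus\cc$ on $X$, and $\Ss'_i$ the subspace of special ones. A system on the family $V$ which is special over $A$ is a map of pairs $(B,A)\rightarrow(\Ss_i,\Ss'_i)$.

\begin{proposition}
\label{systems}
For suitable $c_i$ and $f_i$ there is a holomorphic $(n+1)$-system on $V$, special over $A$, which as a map of pairs is homotopic to a constant map with value in $\Ss'_{n+1}$. We may assume that each section of $\Oo(c_i)$ vanishing on $Z_i$ is a combination of $f_0,\ldots,f_{i-1}$ with holomorphic coefficients.
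\end{proposition}
{\em Proof:}
We construct $i$-systems with these properties by induction, starting from the empty system. Suppose $i\leq n$ and we have a holomorphic $i$-system $M=M_0$, with a homotopy of pairs $M_u$ ending at a constant special system $M_1$. Write $Z=Z_i$ and $\sigma=(0,f_{<i})$.

{\em Step 1: the possible new rows.}
By transversality, every line in a fiber of $W_j$ over $Z_j$ is a limit of lines spanned by values of $f_{<j}$. Hence in any continuous system $\beta_j$ vanishes on $Z_j$, and $\beta$ vanishes on $Z$. It follows that
$$
(\ker M)|_Z=K\oplus W_i|_Z,\qquad K=\ker(\alpha|_Z),
$$
where $K$ has rank $r+1-i\geq\dim Z+2$. Where the system is special, $\tau|_Z$ is a section of $K$.

Call a linear form $\mu:\ker M\rightarrow\Oo(c)$ {\em admissible} if it is nowhere zero and $\mu(\sigma)=0$. Call it {\em special} if also $\mu(\tau)=0$ on $Z$. Any extension of an admissible form to $V\oplus W_i$ can be added to $M$ as a new row, giving an $(i+1)$-system with $c_i=c$. This system is special wherever $M$ and $\mu$ are.

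For $i\geq1$ let $\pi:Y\rightarrow X$ be the blowup of $Z$, with exceptional divisor $D$ (so $Y=X$ and $D=Z$ if $i=1$). The section $\sigma$ determines a line subbundle $\Oo(D)\subset\pi^*\ker M$, which is contained in $\pi^*W_i$. Put
$$
F=(\pi^*\ker M/\Oo(D))^\vee ,
$$
a bundle of rank $r>n$. An admissible form vanishes on $W_i|_Z$, by the limit argument just used. So admissible forms are the same as nowhere zero sections of $F\otimes\pi^*\Oo(c)$ whose restriction to $D$ is pulled back from a section of $K^\vee(c)$ on $Z$. For $i=0$ they are just nowhere zero sections of $K^\vee(c)$, and the steps below which involve $Y$ are omitted. All of this applies to the continuous systems $M_u$ as well.

Choose $d$ such that $\Hh=\pi^*\Oo(d)\otimes\Oo(-D)$ is very ample. We take $c=ed$, with $e$ large in terms of $M$, $Z$ and $\dim B$.

{\em Step 2: a continuous row.}
The constant system $M_1$ has a continuous special admissible form $\mu_1$ independent of $b$. Indeed, since the ranks exceed the complex dimensions, there is no obstruction to choosing a nowhere zero form on $K/\tau$ over $Z$, nor to extending its pullback from $D$ to $Y$.

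Fix a hermitian metric on $E\oplus\cc\oplus W_i$. For $u$ close to $u'$, orthogonal projection $\ker M_u\rightarrow\ker M_{u'}$ is an isomorphism fixing the vectors common to both. In particular it fixes $\sigma$, and it fixes $\tau$ on $A\times Z$. Subdividing $[0,1]$, we transport $\mu_1$ by these projections to a continuous path of admissible forms $\mu_u$ for $M_u$, special over $A$.

{\em Step 3: a holomorphic row.}
We now keep $M$ fixed and deform $\mu_0$. Apply Corollary \ref{easy} on $Z$, first to the family $(K/\tau)^\vee(c)$ over $A$, and then to $K^\vee(c)$ over $B$ relative to $A$. By homotopy extension these give a homotopy of $\mu_0$ through admissible forms, special over $A$, to a form $\mu$ whose restriction to $K$ is holomorphic.

Extend $\mu|_K$ to a holomorphic map $V\rightarrow\Oo(c)$ and compose with the projection $\ker M\rightarrow V$. The result kills $\sigma$. So it defines a holomorphic section $s_0$ of $F\otimes\pi^*\Oo(c)$, which equals $\mu$ on $D$. Since
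$$
F\otimes\pi^*\Oo(c)\otimes\Oo(-eD)=F\otimes\Hh^e,
$$
Theorem \ref{sections} applies on $Y$ with the divisor $eD$ and the pair $(B,\emptyset)$. It deforms $\mu$, without changing it on $D$, to a holomorphic section. This descends to a holomorphic admissible form on $X$, special over $A$.

Extend this form holomorphically to $V\oplus W_i$ to obtain the new row. Extend all the forms in the above homotopies by orthogonal projection, and join the two extensions of the holomorphic form by a segment. This gives the required homotopy from the new system to a constant one. Finally choose $f_i$ by Bertini's theorem. The last assertion of the proposition holds because $c$ is large.
\eop

\numero{The main lemma}

\begin{lemma}
\label{mainLemma}
The pair $(V,\tau)$ is concordant relative to $A$, through families with a continuous nowhere zero section, to a family with a holomorphic nowhere zero section.
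\end{lemma}
{\em Proof:}
Take the system of Proposition \ref{systems}, and write $W$, $f$, $\Ss$, $\Ss'$ for $W_{n+1}$, $f_{<n+1}$, $\Ss_{n+1}$, $\Ss'_{n+1}$. The section $f$ has no zero.

Let $\Tt$ be the space of continuous surjections $M:E\oplus\cc\oplus W\rightarrow W$ whose restriction to $W$ is a real constant $t\geq0$ plus a strictly lower triangular matrix. When $t>0$ this restriction is invertible. In that case surjectivity is automatic and the projection $\ker M\rightarrow E\oplus\cc$ is an isomorphism. In particular $\Tt$ is star-shaped about $M_*=(0,0,1)$.

Let $\widetilde\Tt$ be the space of pairs $(M,\sigma)$ where $M\in\Tt$ and $\sigma$ is a continuous nowhere zero section of $\ker M$. Take $(M_*,\tau)$ as base point. The map $\widetilde\Tt\rightarrow\Tt$ is a fiber bundle over a contractible base, so the inclusion of the fiber over $M_*$ is an equivalence. We have a map
$$
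\Ss\rightarrow\widetilde\Tt,\qquad M\mapsto(M,(0,0,f)).
$$

Let $\Ss''$ be the space of triples $(\alpha,\beta,\delta)$ where $(\alpha,\beta)\in\Ss$ and $\delta$ is a continuous strictly lower triangular endomorphism of $W$ with
$$
\alpha(\tau)+\delta f=0 .
$$
Forgetting $\delta$ maps $\Ss''$ to $\Ss'$. If each $\alpha_j(\tau)$ vanishes in a neighborhood of $Z_j$ then a $\delta$ exists, and such $\alpha$ are dense among those for which $\alpha_j(\tau)$ vanishes on $Z_j$. So $\Ss''\rightarrow\Ss'$ is an equivalence by Lemma \ref{dense}.

We define a nullhomotopy of the composition $\Ss''\rightarrow\Ss\rightarrow\widetilde\Tt$. Write $\alpha'=\alpha|_E$ and put
$$
M(\chi,u)=\bigl(\alpha',\ -(\delta+u)f,\ \beta+\chi(\delta+u)\bigr),\qquad \sigma(\chi)=(0,\chi,f).
$$
Then $M(\chi,u)\sigma(\chi)=\beta f=0$, and $M(0,0)$ is the given system. There is a continuous function $\epsilon>0$ on $\Ss''$ such that $M(\chi,0)$ is surjective for $0\leq\chi\leq\epsilon$. The nullhomotopy has three stages.
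\begin{enumerate}
\item Keep $u=0$ and increase $\chi$ from $0$ to $\epsilon$.
\item Keep $\chi=\epsilon$ and increase $u$ from $0$ to $1$. Here $t=\epsilon u$, so surjectivity persists.
\item Move $M$ linearly to $M_*$. Now $t>0$ throughout. Take the section of $\ker M$ which projects to $\lambda\tau$, with $\lambda$ moving linearly from $\epsilon$ to $1$.
\end{enumerate}
This gives a pointed map from the mapping cone of $\Ss''\rightarrow\Ss$ to $\widetilde\Tt$.

Over $A$ our holomorphic system has a holomorphic $\delta$, by the last assertion of Proposition \ref{systems}. The decomposition $V=\Ee\oplus\Oo$ is holomorphic there, so all three stages consist of holomorphic pairs $(M,\sigma)$. Attach a collar $A\times[0,1]$ to $B$ and extend $(V,\tau)$ constantly along it. This does not change the concordance class relative to the boundary. On the enlarged disc $B^+$ we now have a holomorphic pair $(M,\sigma)$, equal to $(M_*,\tau)$ on the boundary.

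The resulting map $B^+\rightarrow\widetilde\Tt$ is homotopic to the base point relative to the boundary. Indeed it factors through the pointed map from the cone of $A\rightarrow B$ to the cone of $\Ss''\rightarrow\Ss$. The latter cone is equivalent to that of $\Ss'\rightarrow\Ss$, in which our map is nullhomotopic by Proposition \ref{systems}.

Now contract $M$ linearly to $M_*$. The kernels form a concordance from $\ker M$ to $V$, constant on the boundary. Lift this contraction to $\widetilde\Tt$, starting at $\sigma$ and keeping it fixed on the boundary. At the end we obtain a continuous nowhere zero section $\tau'$ of $V$. Since the inclusion of the fiber in $\widetilde\Tt$ is an equivalence, $\tau'$ is homotopic to $\tau$ through nowhere zero sections, relative to the boundary. Thus $(V,\tau)$ is concordant to $(\ker M,\sigma)$, and $\sigma$ is holomorphic.
\eop

\subnumero{Proof of Theorem \ref{main}}

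Let $P$ be the homotopy fiber product of $\Bun_{r+1}\tp$ and $\Map(X,BU(r))$ over $\Map(X,BU(r+1))$. Since $BU(r)$ is the universal sphere bundle over $BU(r+1)$, the space $P$ classifies families of rank $r+1$ with a continuous nowhere zero section. We have maps
$$
\Bun_r\tp\rightarrow\Pp_r\tp\rightarrow P .
$$
A disc in $P$ whose boundary is lifted to $\Bun_r\tp$ is exactly a pair $(V,\tau)$ as in Lemma \ref{mainLemma}. That lemma says that the disc lifts to $\Pp_r\tp$, up to homotopy relative to the boundary. The first map is an equivalence by Lemma \ref{pairs}, so both are equivalences.

Consequently $\Phi(E)\rightarrow\Phi(E\oplus\cc)$ is an equivalence for every $E$ of rank $>n$. Homotopy fibers commute with sequential homotopy colimits, and $X$ is compact. So by Lemma \ref{limit}, the homotopy colimit of the spaces $\Phi(E\oplus\cc^j)$ is the homotopy fiber of $\Kst(X)\rightarrow\Map(X,BU)$ over the class of $E$. This proves the theorem.
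\eop

\numero{The case of surfaces}
\label{ranktwo}

Now $X$ is a surface. By \cite[Theorem 3.7]{FHW}, the map from semi-topological to topological $K$-theory of $X$ is injective on $\pi_0$ and bijective on all higher homotopy groups. Theorem \ref{main} therefore shows that $\Phi(E)$ is empty or contractible in rank $\geq3$. In rank one this is classical and follows from the exponential sequence. Topological bundles on $X$ are determined by their rank and Chern classes, and the criterion for nonemptiness is Schwarzenberger's theorem \cite{Schwarzenberger}. It remains to treat rank two, which we deduce from rank three.

\subnumero{Two monads}

The next two lemmas are pointwise linear algebra, so they hold both for continuous and for holomorphic sections, and in families. Let $\Ee$ have rank two, put $\Lambda=\det\Ee$, and let $\omega:\Ee\otimes\Ee\rightarrow\Lambda$ be the exterior product. Fix an integer $m$ and put $L=\Lambda^{\otimes2}(3m)$. For a nowhere zero section $(t,G)$ of $\Ee(m)\oplus L(m)$, let $N(t,G)$ be the cokernel of
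$$
(t,G):\Oo(-m)\rightarrow\Ee\oplus L .
$$
The first lemma degenerates $\Ee$ to a very unstable bundle. Degenerations of this kind on $\pp^2$ are due to Str\o mme \cite{Stromme}.

\begin{lemma}
\label{first}
Let $(t,h)$ be a nowhere zero section of $\Ee(m)\oplus\Lambda(2m)$. For $u\in\cc$ the maps
$$
\Oo(-m)\rightarrow\Oo(-m)\oplus\Ee\oplus\Lambda(m)\rightarrow\Lambda(m)
$$
given by $(u,t,h)$ and by $(\lambda,x,\nu)\mapsto h\lambda+\omega(t,x)-u\nu$ form a monad. Its cohomology is canonically $\Ee$ for $u=1$, and $N(t,h^2)\otimes\Lambda^{-1}(-2m)$ for $u=0$.
\end{lemma}
{\em Proof:}
The first map is injective and the second surjective at every point, and the composition is zero. For $u=1$ the isomorphism is $(\lambda,x,\nu)\mapsto x-\lambda t$. For $u=0$, map $(\Ee\oplus L)\otimes\Lambda^{-1}(-2m)$ to the cohomology by
$$
(y,\nu)\mapsto(-\omega(t,y),\,hy,\,\nu).
$$
A vector is in the kernel if $\omega(t,y)=0$, $hy=\kappa t$ and $\nu=\kappa h$ for some $\kappa$. Both where $h\neq0$ and where $h=0$, this says that $(y,\nu)$ is a multiple of $(t,h^2)$. The map is then surjective by a count of ranks.
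\eop

For the second lemma write $m=a+d$. Let $g$ be a section of $\Oo(a)$ with zero set $C$, and $s$ a section of $\Ee(a)$ without zeros on $C$. Let $F$ be the cokernel of
$$
(s,g):\Oo(-a)\rightarrow\Ee\oplus\Oo .
$$
We identify $\det F$ with $\Lambda(a)$ so that the exterior product on $F$ is
$$
\omega_F([x,\lambda],[x',\lambda'])=g\,\omega(x,x')-\lambda\,\omega(s,x')-\lambda'\omega(x,s).
$$

The following construction makes sense for any rank two bundle $F$ with determinant $\Lambda(a)$, whether or not it has this form. A {\em datum} on $F$ consists of sections $v$ of $F(d)$, $p$ of $\Oo(d)$, $G_1$ of $L(d)$ and $G_2$ of $\Lambda(3m)$ such that
\begin{center}
$(v,G_1)$ has no zero on $X$, and $v$ and $(p,G_2)$ have no zero on $C$.
\end{center}
It defines a complex
$$
\Oo(-d)\oplus\Lambda\rightarrow F\oplus\Lambda(d)\oplus\Lambda(a)\oplus L\rightarrow\Lambda(m).
$$
The first map has columns $e_1=(v,0,0,G_1)$ and $e_2=(0,p,-g,G_2)$, and the second is
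$$
(x,y_1,y_2,\nu)\mapsto\omega_F(v,x)-gy_1-py_2 .
$$
Looking separately at the points of $C$ and of $X-C$, we see that the first map is injective and the second surjective everywhere. Let $\Psi$ be the cohomology, a bundle of rank two.

\begin{lemma}
\label{second}
Suppose $F$ is the cokernel of $(s,g)$, and that in the datum we have $v=[s',p]$ for a section $s'$ of $\Ee(d)$. Put
$$
w=\omega(s,s'),\qquad t=gs'-ps,\qquad G=gG_1+wG_2 .
$$
Then $(t,G)$ has no zero, and $\Psi$ is canonically isomorphic to $N(t,G)$.
\end{lemma}
{\em Proof:}
For $(x,\nu)\in\Ee\oplus L$ put
$$
\iota(x,\nu)=\bigl([x,0],\ \omega(s',x),\ -\omega(s,x),\ \nu\bigr).
$$
This is a cycle, since $\omega_F(v,[x,0])=g\,\omega(s',x)-p\,\omega(s,x)$. We compute the kernel of the induced map $\Ee\oplus L\rightarrow\Psi$ at a point. If $\iota(x,\nu)=\kappa_1e_1+\kappa_2e_2$ then
$$
(x,0)=\kappa_1(s',p)-\kappa_3(s,g)
$$
for some $\kappa_3$, so $\kappa_1p=\kappa_3g$. The second and third components give $\kappa_3w=\kappa_2p$ and $\kappa_1w=\kappa_2g$. The vector $(g,w,p)$ is nonzero, because $v$ has no zero on $C$. Hence $(\kappa_1,\kappa_2,\kappa_3)=\kappa(g,w,p)$ for some $\kappa$, and $(x,\nu)=\kappa(t,G)$. The source has rank three and the target rank two. So $(t,G)$ is nonzero and spans the kernel, and the map is onto.
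\eop

\subnumero{Proof of Theorem \ref{surfaces} in rank two}

Let $B$ be a disc of dimension $\geq1$ with boundary $A$. Call a marked family over $A$ {\em null} if it extends to a marked family over $B$. This property is unchanged by a marked concordance, or by composing the marking with a fixed isomorphism. We must show that every marked family $\Ee$ of rank two over $A$ is null.

To keep track of markings we use the following convention. Suppose we have a collection of sections of marked families, subject to some nonvanishing conditions. We call it {\em trivialized} if it comes with a homotopy, through continuous collections satisfying the same conditions, to a collection independent of $b$. A family built from a trivialized collection by kernels and cokernels is marked, uniquely up to homotopy. The isomorphisms of Lemmas \ref{first} and \ref{second} respect these markings, since they are defined for continuous sections too. By homotopy extension, a trivialized collection over $A$ extends to a trivialized continuous collection over $B$, provided the marked families involved are defined over $B$.

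{\em Step 1: a null family $F$.}
By the rank three case, $\Ee\oplus\Oo$ extends to a marked family $V$ over $B$. We extend $\Lambda$ over $B$ as $\det V$. Fix a smooth connected hyperplane section $C=\{z=0\}$ and a point $x_0\in C$. Take $a$ large and $g=z^a$.

By Corollary \ref{easy} on $C$, followed by extension to $X$, there is a trivialized holomorphic section $s$ of $\Ee(a)$ without zeros on $C$. Then $(s,g)$ is a trivialized nowhere zero section of $V(a)$ over $A$. By Corollary \ref{easy} on $X$, it extends to a trivialized holomorphic nowhere zero section over $B$. The quotient $F=V/\Oo(-a)$ is a marked family over $B$, with determinant $\Lambda(a)$, which over $A$ is the cokernel of $(s,g)$. From now on $d$ is large in terms of all this, and $m=a+d$.

{\em Step 2: a datum over $A$.}
Since $g(x_0)=0$, the map $[x,\lambda]\mapsto\lambda$ is a nonzero linear form on the fiber at $x_0$ of the cokernel of $(s,g)$. This remains so all along the trivializing homotopy of $s$. We identify these cokernels with the constant one compatibly with this form. Changing the marking of $F$ by a homotopy, we may assume that over $A$ it is given by these identifications.

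By obstruction theory there is a continuous nowhere zero pair $(v,G_1)$, independent of $b$, such that $G_1$ vanishes on $C$, $v$ has no zero on $C$, and the linear form is nonzero on $v(x_0)$. Apply Corollary \ref{easy} to $v$ on $C$ relative to $x_0$, and then to $(v,G_1)$ on $X$ relative to $C$. We obtain a trivialized holomorphic pair over $A$. Lift $v$ to a holomorphic section $(s',p)$ of $\Ee(d)\oplus\Oo(d)$, and lift the homotopy to one ending at a constant section. Then $p(x_0)\neq0$ throughout the homotopy.

Next fix a continuous section $\gamma$ of $\Lambda(3m)$, independent of $b$, with no zero on $C-\{x_0\}$. For each $b\in A$ the zeros of $p_b$ on $C$ form a finite set not containing $x_0$. Holomorphic sections of $\Lambda_b(3m)$ take arbitrary values on this set, because
$$
H^1(C,\Lambda_b(3m-d))=0,\qquad H^1(X,\Lambda_b(3m-1))=0 .
$$
So there is a holomorphic $G_2$ with ${\rm Re}(G_2/\gamma)>0$ on this set. The condition is convex in $G_2$ and open in $(b,G_2)$, so a partition of unity gives such a $G_2$ over all of $A$.

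Now $(v,p,G_1,G_2)$ is a holomorphic datum. We trivialize the whole collection $(s,s',p,G_1,G_2)$ by first moving $G_2$ linearly to $\gamma$ and then following the homotopy above. The pair $(p,G_2)$ acquires no zero on $C$: in the first stage because of the positivity condition, and in the second because $p(x_0)\neq0$.

{\em Step 3: extension over $B$.}
Extend $(v,p,G_1,G_2)$ to a trivialized continuous datum on $F$ over $B$. We make it holomorphic by a homotopy of data, relative to $A$. First apply Corollary \ref{easy} to $v$ on $C$, and make $G_1$ holomorphic on $C$ by a linear homotopy. Next apply the corollary to $(v,G_1)$ on $X$ relative to $C$. Finally apply it to $(p,G_2)$ on $C$, and extend this pair holomorphically to $X$. The ranks in the three applications are $2$, $3$ and $2$, and the dimensions are $1$, $2$ and $1$.

The cohomology $\Psi$ is then a marked family over $B$. By Lemma \ref{second} its restriction to $A$ is $N(t,G)$, where $(t,G)$ is a trivialized holomorphic nowhere zero section of $\Ee(m)\oplus\Lambda^{\otimes2}(4m)$. So $N(t,G)$ is null.

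{\em Step 4: return to $\Ee$.}
By Corollary \ref{easy} there is a trivialized holomorphic nowhere zero section $(t',h)$ of $\Ee(m)\oplus\Lambda(2m)$ over $A$. Then $(t,G)$ and $(t',h^2)$ are trivialized nowhere zero sections of the same family of rank three. The space of continuous nowhere zero sections of a rank three bundle on $X$ is connected. So the two trivializations can be joined to give a homotopy from $(t,G)$ to $(t',h^2)$. Apply Corollary \ref{easy} to this homotopy, over $A\times[0,1]$ and relative to the two ends. We obtain a marked concordance from $N(t,G)$ to $N(t',h^2)$, up to a fixed change of marking.

Hence $N(t',h^2)$ is null. So is its twist by $\Lambda^{-1}(-2m)$, since $\Lambda$ extends over $B$. By Lemma \ref{first}, with $u\in[0,1]$, there is a marked concordance from this twist to $\Ee$. Therefore $\Ee$ is null.
\eop

\numero{Applications}

We begin with the Atiyah--Bott description in dimension two.

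\begin{corollary}
Let $X$ be a surface and $r\geq2$. Fix $c_1$ in the N\'eron--Severi group and any integer $c_2$. The stack of bundles of rank $r$ with these Chern classes is connected, and its realization is equivalent to the classifying space of the gauge group of the underlying topological bundle. Its rational cohomology is the free graded-commutative algebra on the slant products
$$
c_i({\cal U})/\gamma\ \in H^{2i-j},\qquad 1\leq i\leq r,\quad 0\leq j<2i,
$$
where ${\cal U}$ is the universal bundle and $\gamma$ runs through a basis of $H_j(X,{\bf Q})$.
\end{corollary}
{\em Proof:}
By Theorem \ref{surfaces} the realization is one component of $\Map(X,BU(r))$, and this is the classifying space of the gauge group. Rationally $BU(r)$ is the product of the spaces $K({\bf Q},2i)$ for $1\leq i\leq r$. The cohomology is then computed by Thom's theorem, as in \cite[\S 2]{AB}.
\eop

In any dimension we obtain a form of Bass's cancellation theorem for projective varieties. Two bundles are {\em deformation equivalent} if they lie in the same connected component of $\Bun_r$.

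\begin{corollary}
For $r>n$ the map $\Bun_r\tp\rightarrow\Kst(X)$ is $(2r-2n+1)$-connected. In particular, two bundles of rank $r>n$ are deformation equivalent if and only if their classes in $K_0(X)$ are algebraically equivalent. If they become deformation equivalent after adding the same bundle to both, then they are already deformation equivalent.
\end{corollary}
{\em Proof:}
The map $BU(r)\rightarrow BU$ is $(2r+1)$-connected and $X$ has real dimension $2n$. So the right vertical arrow in Theorem \ref{main} is $(2r-2n+1)$-connected, and hence so is the left one.
\eop

\numero{Examples}

\subnumero{Projective spaces and related varieties}

Suppose $X$ is a projective space, a flag variety or a smooth projective toric variety. Then $\Kst(X)\rightarrow\Map(X,BU)$ is an equivalence \cite{FW,FHW}. By Theorem \ref{main},
$$
\Bun_r\tp\ \simeq\ \Map(X,BU(r))\qquad\mbox{for all } r>n .
$$
In particular, two bundles of the same rank $r>n$ on $\pp^n$ with the same Chern classes are deformation equivalent.

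For a smooth projective rational threefold the map of $K$-theories is injective on $\pi_0$ and bijective on higher homotopy groups \cite{FHW}. So in this case $\Phi(E)$ is empty or contractible in every rank $\geq4$.

\subnumero{Griffiths groups}

Let $Q$ be a very general quintic threefold. By Griffiths \cite{Griffiths} it contains two lines $\ell$ and $\ell'$ such that no nonzero multiple of $\ell-\ell'$ is algebraically equivalent to zero. For $n\geq 3$ put $X=Q\times\pp^{n-3}$, place both lines in one copy of $Q$, and let $\xi=[\Oo_\ell]-[\Oo_{\ell'}]$. This class is topologically trivial, since its Chern character vanishes in cohomology and $H^*(X,\zz)$ has no torsion. On the other hand
$$
c_{n-1}(j\xi)=\pm(n-2)!\,j\,(\ell-\ell'),
$$
so the classes $j\xi$ are distinct modulo algebraic equivalence.

By Theorem \ref{main}, the space of holomorphic structures on the trivial bundle of any rank $r>n$ has infinitely many components. Thus Theorem \ref{surfaces} does not extend to threefolds. Moreover a bundle of rank $r\leq n-2$ has $c_{n-1}=0$. So the fiber of $\Kst(X)\rightarrow\Map(X,BU)$ has components which are not reached from $\Phi(\cc^r)$, and the conclusion of Theorem \ref{main} fails on $X$ for $1\leq r\leq n-2$.

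{\em Question:} For $n\geq3$, does Theorem \ref{main} hold in the two remaining ranks, $n-1$ and $n$? Our arguments do not decide this.

\begin{thebibliography}{99}

\bibitem{AH} B. Antieau, J. Heller. Some remarks on topological $K$-theory of dg categories. {\em Proc. Amer. Math. Soc.} 146 (2018).

\bibitem{AKW} A. Asok, S. Kebekus, M. Wendt. Comparing ${\bf A}^1$-$h$-cobordism and ${\bf A}^1$-weak equivalence. arXiv:1410.3038.

\bibitem{AB} M. Atiyah, R. Bott. The Yang--Mills equations over Riemann surfaces. {\em Phil. Trans. Roy. Soc. London A} 308 (1983).

\bibitem{AJ} M. Atiyah, J. Jones. Topological aspects of Yang--Mills theory. {\em Comm. Math. Phys.} 61 (1978).

\bibitem{Aumonier} A. Aumonier. An h-principle for complements of discriminants. {\em Geom. Topol.} 29 (2025); arXiv:2112.00326.

\bibitem{BEHKSY} T. Bachmann, E. Elmanto, M. Hoyois, A. Khan, V. Sosnilo, M. Yakerson. On the infinite loop spaces of algebraic cobordism and the motivic sphere. {\em \'Epijournal G\'eom. Alg\'ebrique} 5 (2021).

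\bibitem{Blanc} A. Blanc. Topological $K$-theory of complex noncommutative spaces. {\em Compositio Math.} 152 (2016).

\bibitem{BHMM} C. Boyer, J. Hurtubise, B. Mann, R. J. Milgram. The topology of instanton moduli spaces I: the Atiyah--Jones conjecture. {\em Ann. of Math.} 137 (1993).

\bibitem{CHK} I. Coskun, J. Huizenga, J. Kopper. Disconnected moduli spaces of stable bundles on surfaces. {\em Bull. London Math. Soc.} 54 (2022).

\bibitem{FHW} E. Friedlander, C. Haesemeyer, M. Walker. Techniques, computations, and conjectures for semi-topological $K$-theory. {\em Math. Ann.} 330 (2004).

\bibitem{FW} E. Friedlander, M. Walker. Semi-topological $K$-theory. In {\em Handbook of $K$-theory}, Springer (2005).

\bibitem{Griffiths} P. Griffiths. On the periods of certain rational integrals I, II. {\em Ann. of Math.} 90 (1969).

\bibitem{Gross} J. Gross. The homology of moduli stacks of complexes. arXiv:1907.03269.

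\bibitem{HL} H. Hamm, L\^e D. T. Un th\'eor\`eme de Zariski du type de Lefschetz. {\em Ann. Sci. \'Ecole Norm. Sup.} 6 (1973).

\bibitem{Hattori} A. Hattori. Topology of $\cc^n$ minus a finite number of affine hyperplanes in general position. {\em J. Fac. Sci. Univ. Tokyo} 22 (1975).

\bibitem{HMR} P. Hilton, G. Mislin, J. Roitberg. {\em Localization of nilpotent groups and spaces.} North-Holland (1975).

\bibitem{Michael} E. Michael. Continuous selections II. {\em Ann. of Math.} 64 (1956).

\bibitem{Moller} J. M. M\o ller. Nilpotent spaces of sections. {\em Trans. Amer. Math. Soc.} 303 (1987).

\bibitem{Mostovoy} J. Mostovoy. Spaces of rational maps and the Stone--Weierstrass theorem. {\em Topology} 45 (2006).

\bibitem{Nori} M. Nori. Zariski's conjecture and related problems. {\em Ann. Sci. \'Ecole Norm. Sup.} 16 (1983).

\bibitem{Schwarzenberger} R. Schwarzenberger. Vector bundles on algebraic surfaces. {\em Proc. London Math. Soc.} 11 (1961).

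\bibitem{Segal} G. Segal. The topology of spaces of rational functions. {\em Acta Math.} 143 (1979).

\bibitem{Simpson} C. Simpson. The topological realization of a simplicial presheaf. Preprint (1996), arXiv:q-alg/9609004.

\bibitem{Stromme} S. A. Str\o mme. Deforming rank two vector bundles on $\pp^2$. {\em Math. Ann.} 263 (1983).

\bibitem{Taubes} C. Taubes. The stable topology of self-dual moduli spaces. {\em J. Differential Geom.} 29 (1989).

\bibitem{Teleman} C. Teleman. Borel--Weil--Bott theory on the moduli stack of $G$-bundles over a curve. {\em Invent. Math.} 134 (1998).

\end{thebibliography}

\end{document}
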